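\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm,bm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vmu}{\bm{\mu}}
\newcommand{\vx}{\bm{x}}
\newcommand{\vy}{\bm{y}}
\newcommand{\vz}{\bm{z}}
\newcommand{\vY}{\bm{Y}}
\newcommand{\hY}{\widehat{\bm{Y}}}
\newcommand{\hP}{\widehat{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\PPAD}{\textsf{PPAD}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\clip}{\mathrm{clip}}
\newcommand{\tent}{\mathrm{hat}}
\newcommand{\sens}{\mathrm{sens}}

\title{Polynomial Lower Bounds for Regret Minimization\\ in Two-Player Normal-Form Games}
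\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Players with small internal regret after $T$ rounds produce an approximate \emph{correlated equilibrium (CE)} that is \emph{$T$-sparse}, that is, a mixture of $T$ product distributions. Anagnostides, Kalavasis, and Sandholm proved lower bounds for sparse CE against a class of sum-of-squares algorithms, and conjectured that the problem is \PPAD-hard. For two players, \PPAD-hardness has so far been established only for constant $T$, and only under the PCP-for-\PPAD{} conjecture. In this paper, we prove it for polynomial $T$ with no assumption: for some absolute constants $c, C > 0$, computing an $n^c$-sparse $n^{-C}$-CE of an $n \times n$ game is \PPAD-complete. The result holds even if the equilibrium is only required to have \emph{rank} at most $n^c$. Consequently, unless \PPAD{} admits polynomial-time algorithms, efficient learners need a number of rounds polynomial in the inverse precision, even when they know the game and coordinate.
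\end{abstract}

\section{Introduction}

One of the basic facts connecting online learning with game theory is that players who minimize internal regret approach the set of \emph{correlated equilibria (CE)}~\cite{Aum74,FV97,HM00}. Standard algorithms reach an $\epsilon$-CE of an $n \times n$ game in $O(\log n/\epsilon^2)$ rounds~\cite{SL05}. Against an adversary, a polynomial dependence on $1/\epsilon$ is unavoidable. Players in a game, however, face each other, and they may know the payoffs and agree on how to play. Could they then converge in far fewer rounds?

Any obstacle must be computational, since playing a Nash equilibrium gives zero regret at once. It can be expressed through the form of the output: $T$ rounds of play yield a mixture of $T$ product distributions, called a \emph{$T$-sparse} distribution~\cite{FGK23}. For $T = 1$, a sparse CE is a Nash equilibrium, and computing one is \PPAD-complete~\cite{DGP09,CDT09}. For $T = n$, one can be found by linear programming. The question is where the problem becomes tractable.

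Anagnostides, Kalavasis, and Sandholm~\cite{AKS24} gave the first evidence of hardness in normal-form games. They ruled out uniform mixtures of $n^{1-o(1)}$ products for algorithms that obliviously round a sum-of-squares (SoS) relaxation with the help of a verification oracle, and conjectured \PPAD-hardness in some regime of sparsity. Very recently, Chen, Daskalakis, Farina, Golowich, and Platanos~\cite{CDF+26} proved \PPAD-hardness for every \emph{constant} $T$; for two players, their result assumes the PCP-for-\PPAD{} conjecture~\cite{BPR16}. Their games have size $s^{\Theta(\log T)}$ for a source instance of size $s$, which puts polynomial sparsity out of reach.

Our contribution is a reduction of size $\poly(s, T)$ that needs no conjecture. It settles the conjecture of~\cite{AKS24} for two players and polynomial sparsity.

\subsection{Preliminaries}

We first introduce what is needed to state the results. The remaining background is in Section~\ref{sec:prels}.

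\paragraph{Two-player games} An $n \times n$ game is given by rational payoff matrices $\mathbf{R}, \mathbf{C} \in [-1,1]^{n \times n}$ for Player $x$ and Player $y$. A distribution $\vmu$ on $[n] \times [n]$ is viewed as an $n \times n$ matrix.

\paragraph{Correlated equilibria and sparsity} A \emph{swap deviation} is a map $\phi : [n] \to [n]$. It is \emph{internal} if it moves at most one action.

\begin{definition}
A distribution $\vmu$ is an \emph{$\epsilon$-CE} if, for every internal deviation $\phi$,
\[
\E_{(i,j) \sim \vmu} [\mathbf{R}_{\phi(i),j} - \mathbf{R}_{i,j}] \le \epsilon
\quad\text{and}\quad
\E_{(i,j) \sim \vmu} [\mathbf{C}_{i,\phi(j)} - \mathbf{C}_{i,j}] \le \epsilon .
\]
It is a \emph{swap $\epsilon$-CE} if this holds for every swap deviation.
\end{definition}

Every $\epsilon$-CE is a swap $n\epsilon$-CE. The deviation sets of~\cite{AKS24,CDF+26} contain all internal deviations, so hardness of $\epsilon$-CE implies hardness under their definitions.

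We call $\vmu$ \emph{$T$-sparse} if $\vmu = \sum_{t=1}^T \alpha_t\, \vx^{(t)} \otimes \vy^{(t)}$ for mixed strategies $\vx^{(t)}, \vy^{(t)}$ and a probability vector $\bm{\alpha}$. It is \emph{uniform} $T$-sparse if one can take $\alpha_t = 1/T$. In either case, $\vmu$ has rank at most $T$.

\subsection{Our results}

We begin with the high-precision regime.

\begin{theorem}
\label{thm:main}
There are absolute constants $c, C > 0$ such that computing an $n^{-C}$-CE of rank at most $n^c$ in an $n \times n$ game is \PPAD-complete. The same holds for $\lfloor n^c \rfloor$-sparse CE and for uniform $\lfloor n^c \rfloor$-sparse CE.
\end{theorem}

If both players have internal regret at most $\epsilon T$ after $T$ rounds, then $\frac{1}{T} \sum_t \vx^{(t)} \otimes \vy^{(t)}$ is an $\epsilon$-CE. This gives the consequence for learning.

\begin{corollary}
Unless $\PPAD \subseteq \mathsf{FP}$, no polynomial-time dynamics guarantee both players average internal regret at most $n^{-C}$ within $n^c$ rounds in every $n \times n$ game. This holds even if the players know the game and communicate freely.
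\end{corollary}

In particular, efficient dynamics cannot converge in $(n/\epsilon)^{o(1)}$ rounds, so the $O(\log n/\epsilon^2)$ bound is optimal in this regime up to the constant in the exponent. For swap deviations, the same relation between sparsity and precision persists at lower precision.

\begin{theorem}
\label{thm:low}
There is an absolute constant $c > 0$ for which the following hold.
\begin{enumerate}
\item For every constant $a \in (0,1]$ and $\epsilon = n^{-a}$, computing a swap $\epsilon$-CE of rank at most $\epsilon^{-c}$ is \PPAD-complete.
\item For every constant $a \in (0,1)$ and $\epsilon = \exp(-(\ln n)^a)$, this problem has no quasipolynomial-time algorithm unless all of \PPAD{} does.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:main} raises the sparsity in~\cite[Theorem~2]{CDF+26} from a constant to a polynomial and removes its assumption. The second part of Theorem~\ref{thm:low} removes the same assumption from~\cite[Theorem~4]{CDF+26}, which treats sparsity $\exp((\ln n)^{a'})$ for $a' < a$. Compared with~\cite{AKS24}, our bounds apply to all polynomial-time algorithms and to arbitrary weights. Our exponent $c$ is small, however, so we do not reach the sparsity $n^{1-o(1)}$ that they exclude for their class of algorithms.

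\subsection{Technical overview}

The proof passes through \emph{expected variational inequalities}~\cite{ZAT+25}. Given a vector field $V$ on $[0,1]^M$, a $\kappa$-solution is a distribution $\nu$ such that $\E_{\vY \sim \nu}[V_b(\vY)(y^\star - Y_b)] \le \kappa$ for every coordinate $b$ and every $y^\star \in [0,1]$. Such distributions can be found in polynomial time~\cite{ZAT+25}. We show that finding one with few atoms is hard, and that a low-rank CE yields one. Our fields are computed by \emph{networks} (Definition~\ref{def:network}), which are circuits that amplify errors only polynomially.

\paragraph{Hardness of solutions with few atoms} We start from a map $F : [0,1]^m \to [0,1]^m$ whose $\gamma$-approximate fixed points are hard to find, where $\gamma$ is a constant (Theorem~\ref{thm:brouwer}).

\begin{theorem}
\label{thm:network}
Given an instance $F$ of Theorem~\ref{thm:brouwer} and $N \in \mathbb{N}$, one can construct, in time polynomial in $N$ and the size of $F$, a network of polynomial size, an inverse-polynomial $\kappa > 0$, and polynomial-time computable maps $\vz_1, \dots, \vz_L : [0,1]^M \to [0,1]^m$ with the following property. Every $\kappa$-solution with at most $N$ atoms has an atom $\vY$ such that $\|F(\vz_\ell(\vY)) - \vz_\ell(\vY)\| \le \gamma/2$ for some $\ell$.
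\end{theorem}

The point $\vY$ consists of $L = O(\log N)$ tables. The vector $\vz_\ell$ is read from the $\ell$th table, at an address obtained by hashing $\vz_1, \dots, \vz_{\ell-1}$. The field pushes the addressed entry toward $F(\vz_\ell)$. If atoms that share an address have nearly the same $\vz_\ell$, this forces $\vz_\ell \approx F(\vz_\ell)$. Otherwise, later addresses tell those atoms apart, and with $N$ atoms that can happen in only $O(\log N)$ layers. A second family of tables evaluates the circuit of $F$, whatever its depth. This is why we need no PCP.

\paragraph{From low rank to few atoms} The second step applies to any network.

\begin{theorem}
\label{thm:simulation}
Given a network of size $S$, $T \in \mathbb{N}$, and $\kappa > 0$, one can construct in time $\poly(S, T, 1/\kappa)$ a game with at least $T$ actions and a number $\epsilon = 1/\poly(S, T, 1/\kappa)$ with the following property. From any $\epsilon$-CE of rank at most $T$, one can compute in polynomial time a list of points that contains the support of a $\kappa$-solution with at most $2T+3$ atoms.
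\end{theorem}

An action has only logarithmically many bits, so it cannot describe a point of $[0,1]^M$. It holds two coordinates and a constant number of hash values, which we call \emph{labels}. A priori, these local views need not come from any distribution over points. The crux is to show that the two players report the same labels (Lemma~\ref{lem:agree}). The rank bound then leaves only $O(T)$ likely values for each label, and an induction along a binary tree assembles them into $O(T)$ actual points (Lemma~\ref{lem:tree}). The game has four rounds regardless of $T$, which keeps its size polynomial.

\subsection{Related work}

The closest work is~\cite{CDF+26}. It encodes an $O(\log T)$-round repeated game in normal form, with transcripts as actions. Zero-sum audits keep the queries uniform, and later rounds get geometrically smaller weights. Our Section~\ref{sec:protocol} is a version of that encoding; the audits are related to the generalized matching pennies gadget~\cite{DGP09}. Their analysis also uses sparsity through the rank of $\vmu$. What we do with the encoding is different: we replace repetition by hashing and table lookups. Their paper also proves hardness of sparse \emph{coarse} CE for three players, and gives algorithms at constant precision; we address neither. A proof of the PCP-for-\PPAD{} conjecture has been announced~\cite{Ope26}, but we do not use it.

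Sparse equilibria were introduced for Markov games by Foster, Golowich, and Kakade~\cite{FGK23}. For concave games, where an action is an entire point, Anagnostides et al.~\cite{ADF+26} proved that CE of polynomial support are \PPAD-hard. Like us, they use logarithmically many copies of Rubinstein's map~\cite{Rub16} and an entropy bound. Their copies have different step sizes and share a transition matrix, a structure that expected variational inequalities do not provide.

We also use several standard tools: imitation payoffs~\cite{MT10,Rub16}, averaging over shifted roundings~\cite{DGP09,CDT09}, locality-sensitive hashing by random projections~\cite{DIIM04}, and polynomial fingerprints. Reasoning with local distributions that agree on their overlaps is familiar from no-signaling proofs~\cite{KRR14}.

\section{Further preliminaries}
\label{sec:prels}

\paragraph{Notation} On $\R^m$ we use the normalized inner product $\langle \vz, \vz' \rangle = \frac{1}{m} \sum_q z_q z'_q$ and its norm $\|\cdot\|$. The norm $\|\cdot\|_1$ is not normalized. We write $t_+ = \max(t,0)$, $\clip(t) = \min(t_+, 1)$, and $\tent(t) = (1-|t|)_+$.

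\subsection{Fixed points in the Euclidean norm}

Our source of hardness is the following theorem of Rubinstein~\cite[Theorem~1.4 and Section~3]{Rub16}; see also~\cite[Theorem~4.3]{Rou18}.

\begin{theorem}[\cite{Rub16}]
\label{thm:brouwer}
There are constants $\Lambda \ge 1$ and $\gamma > 0$ for which the following problem is \PPAD-hard. The input describes a map $F : [0,1]^m \to [0,1]^m$ that is $\Lambda$-Lipschitz in $\|\cdot\|$ and can be evaluated to any fixed precision in polynomial time. The goal is to find $\vz$ with $\|F(\vz) - \vz\| \le \gamma$.
\end{theorem}

We may assume that $m$ is a power of two, by adding coordinates that $F$ maps to $0$ and halving $\gamma$.

\subsection{Networks and expected variational inequalities}

\begin{definition}[Network]
\label{def:network}
A \emph{network} on $[0,1]^M$ is a sequence of functions of $\vY$, called \emph{gates}. The first gate is the constant $0$. Every other gate is a sum of \emph{terms},
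\[
g(\vY) = \sum_t \Gamma_t\big(h_{t,1}(\vY), h_{t,2}(\vY); \vY\big),
\qquad
\Gamma_t(\bm{v}; \vY) = \Gamma_t^0(\bm{v}) + \sum_{b=1}^M \Gamma_t^b(\bm{v})\, Y_b .
\]
Here $h_{t,1}, h_{t,2}$ are earlier gates, and the coefficient functions $\Gamma_t^b : \R^2 \to \R$ are polynomial-time computable on rational inputs. Each term has constants $\lambda_{t,1}, \lambda_{t,2}$ such that $|\Gamma_t(\bm{v};\vY) - \Gamma_t(\bm{v}';\vY)| \le \sum_k \lambda_{t,k} |v_k - v'_k|$ for all $\vY \in [0,1]^M$. The \emph{sensitivity} of $g$ is
\[
\sens(g) = 1 + \sum_{t,k} \lambda_{t,k}\, \sens(h_{t,k}).
\]
The network has \emph{size} $S$ if $S$ bounds $M$, the number of gates, the number of terms per gate, the description length, every $|\Gamma_t^b|$, and every sensitivity. Certain gates $V_1, \dots, V_M$ are designated as outputs.
\end{definition}

Each coordinate $Y_b$ can be made a gate. When we define a gate by a formula, its arguments are tacitly truncated to their known ranges, so that the coefficient functions are bounded. By induction along the network,
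\begin{equation}
\label{eq:lip}
|g(\vY)| \le 2S^3
\quad\text{and}\quad
|g(\vY) - g(\vY')| \le S^2\, \sens(g)\, \|\vY - \vY'\|_1 .
\end{equation}

\begin{definition}
\label{def:solution}
A finitely supported distribution $\nu$ on $[0,1]^M$ is a \emph{$\kappa$-solution} of a network if $\E_{\vY \sim \nu}[V_b(\vY)(y^\star - Y_b)] \le \kappa$ for all $b \in [M]$ and $y^\star \in [0,1]$. Its \emph{atoms} are the points of its support.
\end{definition}

\section{Hard networks for solutions with few atoms}
\label{sec:network}

This section proves Theorem~\ref{thm:network}. Throughout, $\xi \in (0,1)$ is a small constant depending only on $\Lambda$ and $\gamma$. The number of tables is $L = \lceil C_\xi \ln(2N) \rceil$, where $C_\xi$ is a large constant depending on $\xi$.

\subsection{Tables and their addresses}

Addresses are random projections that give geometrically more weight to older tables. For $\bm{D} = (\bm{D}_1, \dots, \bm{D}_L)$ with $\bm{D}_j \in [-1,1]^m$, let $d(\bm{D})^2 = \sum_j 4^j \|\bm{D}_j\|^2$.

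\begin{lemma}
\label{lem:proj}
There are absolute constants $c_1 \in (0,1]$ and $C_1$, and a multiset $\cR$ of rational linear forms computable in time $\poly(m, 2^L)$, with the following properties. The coefficients of each $r \in \cR$ on $\bm{D}_j$ have absolute values summing to at most $4^j$. For every $\bm{D}$ and uniform $r \in \cR$,
\[
\E |r(\bm{D})| \le d(\bm{D})
\quad\text{and}\quad
\pr[\,|r(\bm{D})| < 2\,] \le C_1 (1 + d(\bm{D}))^{-c_1}.
\]
\end{lemma}

\begin{proof}
Write $d = d(\bm{D})$, so $d \le 2^{L+1}$. Take $4$-wise independent uniform pairs $(e_{j,t}, q_{j,t}) \in \{\pm 1\} \times [m]$ for $j \in [L]$ and $t \in [4^j]$. Cubic polynomials over a field of characteristic two give a sample space of size $\poly(m,2^L)$. Let $X = \sum_{j,t} e_{j,t} D_{j,q_{j,t}}$. Then $\E X^2 = d^2$, and $\E X^4 \le 3d^4 + d^2 \le 4d^4$ when $d \ge 1$. In that case, the Paley--Zygmund and Markov inequalities show that $d/2 \le |X| \le 4d$ with probability at least $\frac{9}{64} - \frac{1}{16} > \frac{1}{16}$. Call such samples \emph{good}.

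Let $X_1, \dots, X_L$ come from a stationary walk on an explicit constant-degree expander on the sample space. Set $r(\bm{D}) = \sum_{a=1}^L \varepsilon_a 32^{-a} X_a$, with independent uniform signs $\varepsilon_a$. The claims on the size of $\cR$, the coefficients, and the expectation are immediate.

For the last claim we may assume $d \ge 256$. Let $k = \lfloor \log_{32}(d/8) \rfloor \le L$. By the expander Chernoff bound~\cite{Gil98}, at least $k/32$ of the first $k$ samples are good, except with probability $2e^{-\Omega(k)}$. Fix the walk and all signs other than those of these good samples. If two choices of the remaining signs first differ at index $a \le k$, the values of $r(\bm{D})$ differ by at least
\[
2 \cdot 32^{-a} d \left( \tfrac{1}{2} - \tfrac{4}{31} \right) \ge 32^{-k} d/2 \ge 4 .
\]
Hence at most one choice gives $|r(\bm{D})| < 2$. The probability is therefore at most $2e^{-\Omega(k)} + 2^{-k/32}$.
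\end{proof}

For each $\ell \in [L]$, $r \in \cR$, and integer $a$ with $|a| \le 4^L$, the point $\vY$ has a block $\vY_{\ell,r,a} \in [0,1]^m$. We define gates recursively by
\begin{equation}
\label{eq:lookup}
u_{\ell,r} = r(\vz_{\ell-1}, \dots, \vz_1, \bm{0}, \dots, \bm{0}),
\qquad
\vz_\ell = \E_{r \in \cR} \sum_a \tent(u_{\ell,r} - a)\, \vY_{\ell,r,a}.
\end{equation}
Since $|u_{\ell,r}| \le 4^L$, the weights $\tent(u_{\ell,r} - a)$ sum to one, and $\vz_\ell \in [0,1]^m$. Each coordinate of $\vz_\ell$ has one term per $r$, which is $(1/|\cR|)$-Lipschitz in $u_{\ell,r}$. If $s_\ell$ is the largest sensitivity of a coordinate of $\vz_\ell$, then $s_\ell \le 2 + \sum_{j < \ell} 4^j s_{\ell-j}$. Thus $s_\ell \le 16^\ell \le \poly(N)$. The recursion also shows that $\vz_\ell(\vY)$ can be computed exactly in polynomial time.

Given a distribution $\nu$, consider the following experiment. Draw $\ell \in [L]$ and $r \in \cR$ uniformly and $\vY \sim \nu$, and then draw $a$ with probability $\tent(u_{\ell,r}(\vY) - a)$. Let $\bar{\vz}_{\ell,r,a}$ be the conditional mean of $\vz_\ell(\vY)$ given $(\ell,r,a)$, or $\bm{0}$ if that triple has probability zero. The next lemma says that the address nearly determines $\vz_\ell$.

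\begin{lemma}
\label{lem:isolate}
If $\nu$ has at most $N$ atoms, then $\E \|\vz_\ell(\vY) - \bar{\vz}_{\ell,r,a}\|^2 \le 4\xi$.
\end{lemma}

\begin{proof}
Fix an atom $\vY$. For another atom $\vY'$, let $d_\ell(\vY')^2 = \sum_{k<\ell} 4^{\ell-k} \|\vz_k(\vY) - \vz_k(\vY')\|^2$ for $\ell \le L+2$, with $\vz_{L+1} = \bm{0}$. Then
\begin{equation}
\label{eq:dist}
2 \max\big(d_\ell(\vY'), \|\vz_\ell(\vY) - \vz_\ell(\vY')\|\big) \le d_{\ell+1}(\vY') \le 2(1 + d_\ell(\vY')).
\end{equation}
Define
\[
I_\ell = \sum_{\vY' : d_\ell \le \xi} \nu(\vY'),
\qquad
O_\ell = \sum_{\vY' : d_\ell > \xi} \nu(\vY') (\xi/d_\ell)^{c_1},
\qquad
Z_\ell = I_\ell + O_\ell .
\]
Distances at least double from one layer to the next, so $Z_{\ell+1} \le Z_\ell - (1 - 2^{-c_1}) O_\ell$. Since $Z_1 = 1$ and $Z_{L+2} \ge \nu(\vY)$, we obtain
\begin{equation}
\label{eq:potential}
\sum_{\ell=1}^{L+1} \frac{O_\ell}{Z_\ell} \le \frac{\ln(1/\nu(\vY))}{1 - 2^{-c_1}}.
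\end{equation}

Now fix $\ell$. Call $\vY'$ \emph{near} if $d_{\ell+1}(\vY') \le \xi$, and \emph{far} otherwise. Let $\widetilde{\vY}$ be a fresh sample from the conditional law of the atom given $(\ell,r,a)$. We bound the probability that it is far.

For fixed $r$, let $A_a$ and $B_a$ be the sums of $\nu(\vY') \tent(u_{\ell,r}(\vY') - a)$ over far and near atoms, respectively. Let $\Delta_r$ be the $\nu$-average of $|u_{\ell,r}(\vY) - u_{\ell,r}(\vY')|$ over near atoms. As $\tent$ is $1$-Lipschitz, $\tent(u_{\ell,r}(\vY) - a) \le B_a/I_{\ell+1} + \Delta_r$. At most two values of $a$ have positive weight under $\vY$. Summing over them,
\begin{align*}
\pr[\widetilde{\vY} \text{ far} \mid \ell, r, \vY]
&= \sum_a \tent(u_{\ell,r}(\vY) - a) \frac{A_a}{A_a + B_a} \\
&\le 2\Delta_r + \frac{1}{I_{\ell+1}} \sum_{\vY' \text{ far}} \nu(\vY')\, \one\big[|u_{\ell,r}(\vY) - u_{\ell,r}(\vY')| < 2\big].
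\end{align*}
By Lemma~\ref{lem:proj} and~\eqref{eq:dist}, the average of this over $r$ is at most $2\xi + H O_{\ell+1}/I_{\ell+1}$, where $H = 2C_1 \xi^{-c_1}$. It is also at most $1$, and $\min(1, HO/I) \le (H+1)\, O/(I+O)$.

We average over $\ell$ and $\vY$, using~\eqref{eq:potential} and $\E \ln(1/\nu(\vY)) \le \ln N$. This gives
\[
\pr[\widetilde{\vY} \text{ far}] \le 2\xi + \frac{(H+1) \ln N}{(1-2^{-c_1}) L} \le 3\xi
\]
when $C_\xi$ is large enough. Finally, Jensen's inequality and~\eqref{eq:dist} bound the quantity in the statement by $\E\|\vz_\ell(\vY) - \vz_\ell(\widetilde{\vY})\|^2 \le \xi^2 + 3\xi$.
\end{proof}

\subsection{Evaluating the hard map}

The circuit of $F$ may be deep, so copying it into the network could make the sensitivity exponential. We instead store its wire values in new coordinates and let the solution condition force them to be correct.

\begin{lemma}
\label{lem:eval}
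One can add to the network coordinates, their output gates, and gates $\widehat{F}_1, \dots, \widehat{F}_L$ with values in $[0,1]^m$, keeping its size polynomial, so that the following holds. For a sufficiently small inverse-polynomial $\kappa$, every $\kappa$-solution $\nu$ with at most $N$ atoms satisfies $\E_\nu \|\widehat{F}_\ell - F(\vz_\ell)\|^2 \le 5\xi$ for all $\ell$.
\end{lemma}

\begin{proof}
We treat each $\ell$ separately and write $\vz = \vz_\ell$. Let $k = \lceil (\Lambda+2)/\xi \rceil$ and $D = \lceil m/\xi \rceil$. For a shift $\theta \in \{0, \dots, D-1\}$, define $mk$ \emph{soft bits}
\[
\beta_{q,t} = \clip(Dk z_q - Dt - \theta), \qquad q \in [m],\ 0 \le t < k .
\]
Each $q$ has a fractional soft bit for at most one $\theta$. So for every $\vz$, all but a $\xi$ fraction of the shifts make all soft bits Boolean. In that case, $\frac{1}{k} \sum_t \beta_{q,t}$ is within $1/k$ of $z_q$. There is thus a circuit with polynomially many NAND gates, numbered $1, \dots, J$ in topological order, with the following behavior. From these Boolean inputs it computes $k$ output bits per coordinate, and the vector of their averages is within $(\Lambda+2)/k \le \xi$ of $F(\vz)$.

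Number the soft bits $\beta_1, \dots, \beta_{mk}$, and take a prime $p > 1 + mkN^2/\xi$ of polynomial size. For $\alpha \in [p-1]$, let $H_\alpha(\bm{\beta}) = \sum_i (\alpha^i \bmod p) \beta_i$. For each triple $(\theta, \alpha, e)$ with $e \in \{0, \dots, mkp\}$, add coordinates $W_1, \dots, W_J$. If $y, y'$ denote the soft bits or coordinates that feed NAND gate $j$, set
\[
t_j = \clip(6 - 4(y + y')),
\qquad
E_j = |H_\alpha(\bm{\beta}) - e| + p \sum_i \min(\beta_i, 1-\beta_i) + \sum_{j' < j} |W_{j'} - t_{j'}| .
\]
The output gate of coordinate $W_j$ is $(1 - 4E_j)_+ (t_j - W_j)$. Let $\bm{o} \in [0,1]^m$ be the vector of averages of the coordinates that represent output bits, and put
\[
\widehat{F}_\ell = \E_{\theta,\alpha} \sum_e (1 - 4E_1)_+\, \bm{o} .
\]
At most one $e$ has $E_1 < 1/4$, so $\widehat{F}_\ell \in [0,1]^m$. These gates form a constant number of layers above $\vz$, so all sensitivities remain polynomial.

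Fix $\theta$, and let $\widehat{\bm{\beta}}$ be $\bm{\beta}$ rounded to Boolean values. A nonzero polynomial of degree at most $mk$ has at most $mk$ roots modulo $p$. Hence, for all but a $\xi$ fraction of $\alpha$, the map $H_\alpha$ is injective on the at most $N$ values that $\widehat{\bm{\beta}}$ takes under $\nu$. Fix such an $\alpha$, and fix $e$. If $E_1 < 1/4$ then $H_\alpha(\widehat{\bm{\beta}}) = e$, so all atoms with $E_1 < 1/4$ share the same $\widehat{\bm{\beta}}$. Let $y_j^\star$ be the value of NAND gate $j$ on that input.

The formula for $t_j$ returns the exact NAND whenever its arguments are within $1/4$ of Boolean values. By induction on $j$, the condition $E_j < 1/4$ therefore implies $t_j = y_j^\star$. Definition~\ref{def:solution}, applied to $W_j$ and $y_j^\star$, now gives
\[
\E_\nu \big[(1 - 4E_j)_+ (y_j^\star - W_j)^2\big] \le \kappa .
\]
Thus, with probability at most $128 J^2 \kappa/\xi^2$, both $E_j \le 1/8$ and $|W_j - y_j^\star| > \xi/(8J)$ hold. For small $\kappa$, the union of these events over all $j$ and $e$ has probability at most $\xi$.

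Outside that union, if the soft bits are Boolean, then $E_1 = 0$ for one $e$ and $E_1 \ge 1$ for the others. For that $e$, induction on $j$ shows that every $W_j$ is within $\xi/(8J)$ of $y_j^\star$. Hence $\|\bm{o} - F(\vz)\| \le 2\xi$. Adding the three failure probabilities gives $\E\|\widehat{F}_\ell - F(\vz)\| \le 5\xi$. The claim follows because this norm is at most $1$.
\end{proof}

It remains to specify the field on the tables.

\begin{proof}[Proof of Theorem~\ref{thm:network}]
The output gates of the block $\vY_{\ell,r,a}$ are the coordinates of
\[
\tent(u_{\ell,r} - a)\, (\widehat{F}_\ell - \vY_{\ell,r,a}).
\]
Let $\nu$ be a $\kappa$-solution with at most $N$ atoms, where $\kappa$ satisfies Lemma~\ref{lem:eval} and $(2 \cdot 4^L + 1)\kappa \le \xi$. Apply Definition~\ref{def:solution} to each block, with test point $F(\bar{\vz}_{\ell,r,a})$. Summing over $a$ and averaging over the other indices, we find that in the experiment of Lemma~\ref{lem:isolate},
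\[
\E \big\langle \widehat{F}_\ell - \vY_{\ell,r,a},\ F(\bar{\vz}_{\ell,r,a}) - \vY_{\ell,r,a} \big\rangle \le \xi .
\]
Since $2\langle \bm{v}, \bm{v}' \rangle \ge \|\bm{v}\|^2 - \|\bm{v} - \bm{v}'\|^2$, Lemmas~\ref{lem:isolate} and~\ref{lem:eval} give
\[
\E\|\widehat{F}_\ell - \vY_{\ell,r,a}\|^2 \le 2\xi + \E\|\widehat{F}_\ell - F(\bar{\vz}_{\ell,r,a})\|^2 \le 12\xi + 8\Lambda^2 \xi .
\]
By~\eqref{eq:lookup}, $\vz_\ell$ is the conditional mean of $\vY_{\ell,r,a}$ given $\ell$ and $\vY$. So the same bound holds for $\E\|\widehat{F}_\ell - \vz_\ell\|^2$. Using Lemma~\ref{lem:eval} once more, $\E\|F(\vz_\ell) - \vz_\ell\|^2 = O(\Lambda^2 \xi)$, which is at most $\gamma^2/4$ for small $\xi$.
\end{proof}

\section{Enforcing protocols under correlated equilibria}
\label{sec:protocol}

We will describe our game as a four-round \emph{protocol}. In round $k$, each player has a \emph{coin} in a finite set $U_k$, followed by an \emph{answer} in a finite set $A_k$. A \emph{transcript} lists one player's four coins and answers. The \emph{history} of a coin is the part of the transcript before it. For each round, each player has a \emph{loss} in $[-1,1]$. It depends on the player's own transcript up to the end of that round, and on the entire transcript of the opponent.

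\begin{definition}
A distribution on pairs of transcripts is \emph{fair} if every coin is uniform conditioned on its history and on the opponent's entire transcript. It is \emph{$\delta$-obedient} if, for each $k$, neither player can lower its expected round-$k$ loss by more than $\delta$ by replacing its $k$th answer with a function of its own entire transcript.
\end{definition}

The construction below follows the audit idea of~\cite{CDF+26}. We add a projection step that makes fairness exact.

\begin{lemma}
\label{lem:protocol}
Given a protocol with $n_0$ transcripts and $\delta \in (0,1)$, one can construct in polynomial time a game with between $n_0$ and $n_0^5$ actions, and $\epsilon = \poly(\delta/n_0)$, with the following property. From any $\epsilon$-CE of rank at most $T$, one can compute in polynomial time a fair $\delta$-obedient distribution of rank at most $T+1$.
\end{lemma}

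\begin{proof}
A \emph{bet} for round $k$ is a pair $e = (\pi, u)$, where $\pi$ is a possible history of the $k$th coin and $u \in U_k$. For a transcript $i$, set
\[
\chi_e(i) = \one[\text{the $k$th coin of $i$ has history $\pi$}] \cdot \big(\one[\text{that coin equals } u] - 1/|U_k|\big).
\]
An action consists of a transcript and one bet per round. Let $\rho \le 1/2$. If Player $x$ plays $(i, e_1, \dots, e_4)$ and Player $y$ plays $(j, e'_1, \dots, e'_4)$, then Player $x$ receives one quarter of
\begin{equation}
\label{eq:payoff}
\sum_{k=1}^4 \Big( \rho^{2k-2} \big(\chi_{e_k}(j) - \chi_{e'_k}(i)\big) - \rho^{2k-1}\, \mathrm{loss}_k(i,j) \Big).
\end{equation}
The payoff of Player $y$ is defined analogously. With $n$ actions and $\epsilon = \rho^8/(4n)$, no randomized swap deviation increases~\eqref{eq:payoff} by more than $\rho^8$ in expectation. Let $\vmu$ be the marginal of the equilibrium on transcripts; its rank is at most $T$.

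Suppose that Player $x$ changes its $k$th answer. Apart from $\mathrm{loss}_k$, only terms of weight at most $\rho^{2k}$ change, by at most $4\rho^{2k}$ in total. Hence $\vmu$ is $5\rho$-obedient.

Suppose instead that Player $x$ resamples its $k$th coin uniformly. Then $\chi_{e'_k}(i)$ has mean zero afterward, and the other terms change by at most $4\rho^{2k-1}$. Hence $\E \chi_{e'_k}(i) \le 5\rho$ in equilibrium. Player $y$ can choose its $k$th bet as a function of $j$ without affecting its other terms, so
\[
\sum_j \max_e \sum_i \vmu_{i,j}\, \chi_e(i) \le 6\rho ,
\]
where $e$ ranges over the bets for round $k$. Because $\sum_u \chi_{(\pi,u)} = 0$, each maximum is nonnegative, and each inner sum has absolute value at most $6\rho n_0$. The same holds with the players exchanged.

Let $\bm{\Pi}$ be the orthogonal projection onto the span of all the $\chi_e$. Fairness means precisely that $\bm{\Pi}\vmu = \vmu\bm{\Pi} = \bm{0}$. The bets of round $k$ span the functions of the $k$th coin and its history that have mean zero over the coin. These four subspaces are mutually orthogonal, and orthogonal to the constants. Each entry of the projection of a vector $\bm{v}$ onto one of them equals $\sum_i v_i \chi_e(i)$ for some $e$, divided by a positive integer. So $\bm{\Pi}\vmu$ and $\vmu\bm{\Pi}$ have Frobenius norm $O(\rho n_0^2)$.

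It follows that $(\mathbf{I} - \bm{\Pi}) \vmu (\mathbf{I} - \bm{\Pi})$ is entrywise within $O(\rho n_0^2)$ of $\vmu$. It has total mass one and rank at most $T$, and it satisfies the fairness equations. Mixing it with the uniform distribution, with weight $O(\rho n_0^4)$, makes it nonnegative and adds at most one to the rank. The result is fair and $O(\rho n_0^4)$-obedient. We take $\rho$ to be a small constant times $\delta/n_0^4$.
\end{proof}

We will use fairness repeatedly in the following form.
\begin{itemize}
\item[(F)] Condition a coin to equal a fixed value, or any function of its history and the opponent's transcript. This does not change the joint law of that history and the opponent's transcript.
\end{itemize}

\section{Extracting few points from low-rank equilibria}
\label{sec:simulation}

We now prove Theorem~\ref{thm:simulation}. Let $G$ be the number of gates. Enlarging $S$, we assume $S \ge \max(2, T, 1/\kappa)$. We write $O^*(t)$ for $S^{O(1)} t$, where the exponent is absolute and independent of the parameters below. Let $K$ be a sufficiently large constant power of $S$. Set $N = 2T+3$, choose a prime $p$ with $KMN^4 < p \le 2KMN^4$, and put
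\[
B = KMp, \qquad \Theta = B^{24}, \qquad \tau = \frac{1}{5K\Theta}.
\]

\subsection{The protocol}

A \emph{shift} is a number $\theta \in \{0, 1/\Theta, \dots, 1 - 1/\Theta\}$. It rounds $w \in [0,1]$ to $[w]_\theta = \lfloor Kw + \theta \rfloor \in \{0, \dots, K\}$.

Splitting $[M]$ into halves recursively gives a binary tree of intervals. A \emph{form} is a pair $f = (\alpha, I)$, where $\alpha \in [p-1]$ and $I$ is an interval of the tree. Its coefficients are $f_b = (\alpha^b \bmod p) \one[b \in I]$, and we write $f(\vx) = \sum_b f_b x_b$. A \emph{root form} has $I = [M]$. Two distinct vectors in $\{0, \dots, K\}^I$ have the same value under $(\alpha, I)$ for at most $M$ choices of $\alpha$, since their difference defines a nonzero polynomial modulo $p$.

The rounds are as follows. Primes refer to the opponent.
\begin{enumerate}
\item The coin is $\sigma = (\theta, f_0, \dots, f_8, g_1, g_2)$, consisting of a shift, a root form $f_0$, eight arbitrary forms, and two gates. The answer gives a \emph{label} $P_f \in [0,B]$ for each listed form and a value $v_g \in [-B,B]$ for each listed gate.
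\item The coin is a \emph{guess} $\omega \in U_1 \times A_1$. It is \emph{correct} if it equals the opponent's first coin and answer. The answer gives a second label $Q_f \in [0,B]$ for each listed form.
\item The coin is a coordinate $b_1 \in [M]$, and the answer is $w_1 \in [0,1]$.
\item The coin is a coordinate $b_2 \in [M]$, and the answer is $w_2 \in [0,1]$.
\end{enumerate}
Answers in the first two rounds are multiples of $1/\Theta$. Those in the last two are multiples of $\eta^4$, where $\eta = \tau^2/(\Theta |U_1|^2 |U_2| M^2)$. If a form or gate is listed more than once, our statements apply to each occurrence.

Given a shift $\theta$ and a form $f$, define for $a \in \{1,2\}$
\[
s_a = M f_{b_a} [w_a]_\theta
\quad\text{and}\quad
s'_a = M f_{b'_a} [w'_a]_\theta ,
\]
which lie in $[0,B]$. For a gate $g$ with terms $\Gamma_t$, let $\bm{v}'$ be the opponent's two gate values, and define
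\[
\mathrm{est}_g = G^2 \sum_t \one\big[(g'_1,g'_2) = (h_{t,1}, h_{t,2})\big] \Big( \Gamma_t^0(\bm{v}') + M\, \Gamma_t^{b'_1}(\bm{v}')\, w'_1 \Big).
\]
Each player computes $s'_1$ using its own shift and the form $f$ in question, and incurs these losses:
\begin{align*}
\text{round 1:}\quad & \textstyle\sum_f (P_f - s'_1)^2 + \sum_g (v_g - \mathrm{est}_g)^2, \\
\text{round 2:}\quad & \textstyle\one[\omega \text{ is correct}] \sum_f (Q_f - s'_1)^2, \\
\text{round } 2+a\text{:}\quad & \textstyle\sum_{a'=1}^2 \one[b_a = b'_{a'}] (w_a - w'_{a'})^2 .
\end{align*}
In round 3, Player $x$ has the additional loss $-(2\eta/B)\, \one[g'_1 = V_{b_1}]\, v'_{g'_1} w_1$. All losses are divided by a common polynomial factor so that they lie in $[-1,1]$.

The number of transcripts is $n_0 = \poly(S)$. We apply Lemma~\ref{lem:protocol} with $1/\delta$ a sufficiently large constant power of $n_0$. From now on, $(i,j)$ is drawn from the resulting fair $\delta$-obedient distribution of rank at most $T+1$. Unprimed symbols belong to Player $x$.

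\subsection{The players agree}

A \emph{context} is a conditioning on the values of $\sigma$ and $\sigma'$, possibly together with the event that the guess of Player $x$ is correct. We first record what obedience implies.

\begin{lemma}
\label{lem:means}
Conditioned on any event of probability at least $n_0^{-3}$, the answers $P_f$ and $v_g$ are within expected distance $2/\Theta$ of $\E[s'_1 \mid i]$ and $\E[\mathrm{est}_g \mid i]$, respectively. If the event implies that the guess is correct, then $Q_f$ is within expected distance $2/\Theta$ of $\E[s'_1 \mid i, \omega \text{ correct}]$. The same holds for Player $y$.
\end{lemma}

\begin{proof}
Each conditional mean lies in the range of the corresponding answer; for $\mathrm{est}_g$, it is at most $2S^3$ in absolute value by fairness. Consider moving the answer to the grid point nearest this mean. Given $i$ (and a correct guess, in the case of $Q_f$), the quadratic loss falls by at least the squared distance to the mean, minus $1/\Theta^2$. This gain is nonnegative and its expectation is at most $\poly(n_0)\delta$. So it remains below $1/\Theta^2$ in expectation after the conditioning.
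\end{proof}

\begin{lemma}
\label{lem:leaves}
Let $b \in [M]$. In every context, and for all $a, a' \in \{1,2\}$,
\begin{equation}
\label{eq:close}
\pr\big[\,|w_a - w'_{a'}| > \tau \ \big|\ b_a = b'_{a'} = b\,\big] = O(1/\Theta).
\end{equation}
Moreover, for every $y^\star \in [0,1]$,
\begin{equation}
\label{eq:drift}
\E\big[v'_{g'_1} (y^\star - w_1) \ \big|\ b_1 = b,\ g'_1 = V_b\big] \le O(1/K).
\end{equation}
\end{lemma}

\begin{proof}
For each of the four answers $w \in \{w_1, w_2, w'_1, w'_2\}$, consider the following deviation: when its coin is $b$, move it to the grid point nearest $w + \eta^2 (y^\star - w)$. Before normalization, the loss changes by $\eta^2 (y^\star - w)$ times its derivative in $w$, up to an error $O(\eta^4)$. We add the four obedience inequalities and use
\[
-(w-w')(y^\star - w) - (w'-w)(y^\star - w') = (w-w')^2 .
\]
This gives
\[
\sum_{a,a'} \E\big[\one[b_a = b'_{a'} = b] (w_a - w'_{a'})^2\big]
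+ \frac{\eta}{B}\, \E\big[\one[b_1 = b, g'_1 = V_b]\, v'_{g'_1} (y^\star - w_1)\big] \le O(\eta^2).
\]
The second summand is at least $-\eta$, so the first is $O(\eta)$. The event conditioned on in~\eqref{eq:close}, including the context, has probability at least $1/(|U_1|^2 |U_2| M^2)$. Markov's inequality and the choice of $\eta$ give~\eqref{eq:close}. The first summand is nonnegative, so the left side of~\eqref{eq:drift} is at most $O(\eta B M G) \le O(1/K)$.
\end{proof}

Call a shift $\theta$ \emph{good} if, with probability at least $1 - \Theta^{-1/2}$, the answer $w_1$ is farther than $2\tau$ from every discontinuity of $[\cdot]_\theta$. The $2\tau$-neighborhoods for different shifts are disjoint. Hence all but a $\Theta^{-1/2}$ fraction of shifts are good. We write $\approx$ for equality up to $O(B^{-9})$.

\begin{lemma}[Exchange]
\label{lem:exchange}
Let $\theta$ be any good shift. In every context, and for all $a, a', b$,
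\begin{equation}
\label{eq:round}
\pr\big[\,[w_a]_\theta \ne [w'_{a'}]_\theta \ \big|\ b_a = b'_{a'} = b\,\big] = O(M/\sqrt{\Theta}).
\end{equation}
If $\psi \in [-B,B]$ depends only on the histories of $b_a$ and $b'_{a'}$, then $\E[\psi s_a] \approx \E[\psi s'_{a'}]$ in every context and for every form $f$.
\end{lemma}

\begin{proof}
By~\eqref{eq:close}, it suffices for~\eqref{eq:round} to bound the probability that $w'_{a'}$ is within $\tau$ of a discontinuity. By (F), this probability is unchanged if we condition only on $\sigma'$ and $b_1 = b'_{a'} = b$. Under that conditioning, $w_1$ is within $\tau$ of $w'_{a'}$ except with probability $O(1/\Theta)$. Also, by (F), $w_1$ has its law given $b_1 = b$. Since $\theta$ is good, the probability is $O(M/\sqrt{\Theta})$.

For the second claim, conditioning on $b_a = b'_{a'}$ leaves $\E[\psi s_a]$ unchanged, by (F) for the coin $b'_{a'}$. It also leaves $\E[\psi s'_{a'}]$ unchanged, by (F) for the coin $b_a$. After this conditioning,~\eqref{eq:round} bounds the difference by $O(B^2 M/\sqrt{\Theta}) = O(B^{-9})$.
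\end{proof}

We come to the key step. Each label behaves like the hash value in all second-order moments. There is not yet a joint distribution of all coordinates, so we cannot deduce from this alone that the two labels are close. The second label $Q_f$ supplies an actual random variable with which both can be compared.

\begin{lemma}
\label{lem:agree}
If $\sigma$ and $\sigma'$ have the same good shift and both list $f$, then $\E[(P_f - P'_f)^2 \mid \sigma, \sigma'] \approx 0$.
\end{lemma}

\begin{proof}
Let $\E_0$ denote expectation given $\sigma, \sigma'$. Let $\E_1$ also condition on the guess of Player $x$ being correct. Let $c$ be either $P_f$ or $P'_f$. Under $\E_1$, the transcript $i$ determines $\sigma'$ and $c$. So Lemma~\ref{lem:means} gives $\E_1[\psi Q_f] \approx \E_1[\psi s'_1]$ for every function $\psi \in [-B,B]$ of $i$. Therefore,
\begin{align*}
\E_1 (Q_f - c)^2
&\approx \E_1[(Q_f - c)(s'_1 - c)] && \text{(Lemma~\ref{lem:means})} \\
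&\approx \E_1[(Q_f - c)(s_1 - c)] && \text{(exchange $s'_1$ with $s_1$)} \\
&\approx \E_1[(s'_1 - c)(s_1 - c)] && \text{(Lemma~\ref{lem:means})} \\
&\approx \E_1[(s'_1 - c)(s'_2 - c)] && \text{(exchange $s_1$ with $s'_2$)} \\
&= \E_0[(s'_1 - c)(s'_2 - c)] && \text{((F) for the coin $\omega$)} \\
&\approx \E_0[(s'_1 - c)(s_1 - c)] && \text{(exchange $s'_2$ with $s_1$).}
\end{align*}

We claim that the last expression is $\approx 0$. Take $c = P_f$. Keeping $\theta$ and $f$ fixed, an exchange shows that for \emph{every} value of $\sigma'$,
\[
\E[(s'_1 - P_f)(s_1 - P_f) \mid \sigma, \sigma'] \approx \E[(s_2 - P_f)(s_1 - P_f) \mid \sigma, \sigma'].
\]
The right side does not depend on $\sigma'$, by (F). So the left side is $\approx$ its own average over $\sigma'$, namely $\E[(s'_1 - P_f)(s_1 - P_f) \mid \sigma]$. This average is $\approx 0$ by Lemma~\ref{lem:means}, because $s_1 - P_f$ is a function of $i$. The case $c = P'_f$ is the same with the players exchanged.

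Thus $\E_1(Q_f - P_f)^2 \approx 0$ and $\E_1(Q_f - P'_f)^2 \approx 0$, which give $\E_1(P_f - P'_f)^2 \approx 0$. By (F), this last quantity equals $\E_0(P_f - P'_f)^2$.
\end{proof}

Let $\hP_f$ be the integer nearest to $P_f$, and put $\zeta = M/B^4$. Note that $M^2 \zeta \le 1/K$.

\begin{lemma}
\label{lem:labels}
Fix a good shift $\theta$, and condition on first coins that have this shift and list the forms involved. For either player, each of (a)--(c) fails with probability $O(\zeta)$.
\begin{enumerate}
\item[(a)] $\hP_f = \hP'_f$.
\item[(b)] $\hP_{(\alpha,I)} = \hP_{(\alpha,I_0)} + \hP_{(\alpha,I_1)}$, where $I_0, I_1$ are the halves of $I$.
\item[(c)] $\hP_f = f_b [w_1]_\theta$, when $f = (\alpha, \{b\})$ and we also condition on $b_1 = b$.
\end{enumerate}
Here (a) conditions on both first coins, and (b) and (c) on the player's own. Furthermore, up to total variation distance $O(\zeta)$, the joint law of the rounded labels of a set of forms does not depend on the player, or on which coin with shift $\theta$ lists them.
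\end{lemma}

\begin{proof}
Before rounding the labels, each identity holds with expected error $O(B^{-4})$. For (a), this is Lemma~\ref{lem:agree}. For (b), it follows from Lemma~\ref{lem:means} and linearity of conditional expectation. For (c), we have $\E[s'_1 \mid i] = f_b\, \E[[w'_1]_\theta \mid i, b'_1 = b]$, and we apply Lemma~\ref{lem:means} and~\eqref{eq:round}.

Let $d_f$ be the largest expected distance from $P_f$ to $\Z$, over both players and all coins with shift $\theta$ that list $f$. Any two coins of one player can be compared with a common coin of the opponent, whose transcript has the same law in both cases by (F). So these expected distances are all equal up to $O(B^{-4})$. Then (c) and (F) give $d_{(\alpha,\{b\})} = O(B^{-4})$, while (b) gives $d_{(\alpha,I)} \le d_{(\alpha,I_0)} + d_{(\alpha,I_1)} + O(B^{-4})$. Summing over the tree, $d_f = O(\zeta)$ for every $f$.

Markov's inequality now yields (a)--(c). The last claim follows from (a), by the same comparison with a common coin.
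\end{proof}

\subsection{From labels to points}

The next lemma is the only place where we use the rank.

\begin{lemma}
\label{lem:list}
For each shift $\theta$ and form $f$, one can compute a set $\cL_f$ of fewer than $N$ integers. If $\theta$ is good, then $\pr[\hP_f \notin \cL_f \mid \sigma] = O(\zeta)$ for every coin $\sigma$ with shift $\theta$ that lists $f$.
\end{lemma}

\begin{proof}
Give both players the same coin with shift $\theta$ that lists $f$. Let $\mathbf{A}$ be the conditional joint law of $(\hP_f, \hP'_f)$, a matrix of rank at most $T+1$. Let $\cL_f$ index the rows whose diagonal entry exceeds half of the row sum. Divide these rows by their sums, and keep only the columns in $\cL_f$. The resulting matrix is substochastic, so its eigenvalues have modulus at most one. At most $T+1$ of them are nonzero, and the trace is at least $|\cL_f|/2$. Hence $|\cL_f| \le 2T+2$.

The remaining rows have total mass at most twice the off-diagonal mass of $\mathbf{A}$. This is $O(\zeta)$ by Lemma~\ref{lem:labels}, which also transfers the bound to other coins.
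\end{proof}

\begin{lemma}
\label{lem:tree}
For each shift $\theta$, one can compute a set $\cX_\theta \subseteq \{0, \dots, K\}^M$ with $|\cX_\theta| < N$, and a root form $f^\star$ that is injective on it, such that the following holds when $\theta$ is good. Given a coin of either player that has shift $\theta$ and lists $f^\star$ and $f$, with probability $1 - O(1/K)$ there is $\vx \in \cX_\theta$ with $\hP_{f^\star} = f^\star(\vx)$ and $\hP_f = f(\vx)$.
\end{lemma}

\begin{proof}
For each interval $I$ of the tree, we construct a set $\cX_I \subseteq \{0, \dots, K\}^I$ with $|\cX_I| < N$, and a form $f^I = (\alpha_I, I)$ injective on it. They will satisfy the statement for all forms $f = (\alpha, J)$ with $J \subseteq I$, with some failure probability $e_I$. By Lemma~\ref{lem:labels}, it suffices to check this for one coin, at an additive cost $O(\zeta)$.

For $I = \{b\}$, take $\alpha_I = 1$ and $\cX_I = \cL_{f^I} \cap \{0, \dots, K\}$. The event in question concerns only the first round, so by (F) we may condition on $b_1 = b$. Lemmas~\ref{lem:labels}(c) and~\ref{lem:list} give $e_I = O(\zeta)$.

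Now let $I$ have halves $I_0, I_1$. Since $p - 1 > MN^4$, we can choose $\alpha_I$ so that $f^I$ is injective on $\cX_{I_0} \times \cX_{I_1}$. Set
\[
\cX_I = \{ \vx \in \cX_{I_0} \times \cX_{I_1} : f^I(\vx) \in \cL_{f^I} \}.
\]
Then $|\cX_I| < N$. Take a coin that lists $f^{I_0}$ and $f^{I_1}$, the form $f^I$ and its two halves, the form $f$, and the two halves of $f$ if $J = I$. These are at most eight forms.

Apply the induction hypothesis to the halves of $f^I$, and to $f$ or its halves, at most four times in all. Within each half of $I$, all applications produce the same vector, by injectivity of $f^{I_0}$ and $f^{I_1}$. By Lemma~\ref{lem:labels}(b), the concatenation $\vx$ satisfies $\hP_{f^I} = f^I(\vx)$ and $\hP_f = f(\vx)$. By Lemma~\ref{lem:list}, it lies in $\cX_I$. Accounting for the failure probabilities,
\[
e_I \le 4 \max(e_{I_0}, e_{I_1}) + O(\zeta).
\]
The tree has depth $\lceil \log_2 M \rceil$, so $e_{[M]} = O(M^2 \zeta) = O(1/K)$.
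\end{proof}

We can now attach a point to each transcript. Call a first coin \emph{decodable} if its shift $\theta$ is good and its root form $f_0$ is injective on $\cX_\theta$. For any choice of the two gates, the fraction of coins that are not decodable is at most $\Theta^{-1/2} + MN^2/(p-1) = O(1/K)$.

If $\sigma$ is decodable and some $\vx \in \cX_\theta$ has $f_0(\vx) = \hP_{f_0}$, set $\hY = \vx/K$. Otherwise set $\hY = \bm{0}$. Define $\hY'$ for Player $y$ in the same way. Both points depend only on the first round.

\begin{lemma}
\label{lem:decode}
For all decodable $\sigma, \sigma'$ and all $b$,
\[
\E\big[|w_1 - \widehat{Y}_b| \ \big|\ \sigma, b_1 = b\big] = O(1/K)
\quad\text{and}\quad
\E\big[\|\hY - \hY'\|_1 \ \big|\ \sigma, \sigma'\big] = O(M/K).
\]
The first bound also holds for Player $y$.
\end{lemma}

\begin{proof}
For the first bound, (F) lets us condition further on $b'_1 = b$ and on a coin of Player $y$ with the same shift that lists $f^\star$, $f_0$, and $(1,\{b\})$. Two applications of Lemma~\ref{lem:tree} give a single $\vx \in \cX_\theta$ with $\hP'_{f_0} = f_0(\vx)$ and $\hP'_{(1,\{b\})} = x_b$. Lemma~\ref{lem:labels}(a) then gives $\hY = \vx/K$, and Lemma~\ref{lem:labels}(c) gives $x_b = [w'_1]_\theta$. By~\eqref{eq:close}, $|w_1 - w'_1| \le \tau$. All of this holds with probability $1 - O(1/K)$, and it implies $|w_1 - \widehat{Y}_b| \le 1/K + \tau$. The argument for Player $y$ is the same.

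For the second bound, fix $b$ and condition on $b_1 = b'_1 = b$, which does not change the law of $(\hY, \hY')$. Compare $\widehat{Y}_b$ with $\widehat{Y}'_b$ through $w_1$ and $w'_1$, and sum over $b$.
\end{proof}

Averaging over coins, these bounds also hold when we condition only on the gates in $\sigma$ and $\sigma'$. It remains to check that the players evaluate the network correctly at their decoded points.

\begin{lemma}
\label{lem:gates}
For either player, any pair $(g_1,g_2)$, and $g \in \{g_1,g_2\}$, we have $\E[|v_g - g(\hY)| \mid g_1,g_2] = O^*(1/K)$.
\end{lemma}

\begin{proof}
Let $e(g)$ be the largest such error, over both players and all pairs containing $g$. By Lemma~\ref{lem:means} and fairness, $v_g$ is within expected distance $2/\Theta$ of
\[
\sum_t \E\Big[ \Gamma_t^0(\bm{v}') + M\, \Gamma_t^{b'_1}(\bm{v}')\, w'_1 \ \Big|\ i,\ (g'_1,g'_2) = (h_{t,1},h_{t,2}) \Big].
\]
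By Lemma~\ref{lem:decode}, replacing $w'_1$ with $\widehat{Y}'_{b'_1}$ costs $O^*(1/K)$ in expectation. The coin $b'_1$ is uniform given $i$ and its own history, so the integrand may then be replaced by $\Gamma_t(\bm{v}'; \hY')$.

Next, replace $\bm{v}'$ with $(h_{t,1}(\hY'), h_{t,2}(\hY'))$. This costs at most $\sum_{t,k} \lambda_{t,k}\, e(h_{t,k})$, since conditioning on the player's own gates does not change the law of the opponent's transcript. Finally, replacing $\hY'$ with $\hY$ costs $O^*(1/K)$, by~\eqref{eq:lip} and Lemma~\ref{lem:decode}, and leaves exactly $g(\hY)$. Hence
\[
e(g) \le e_0 + \sum_{t,k} \lambda_{t,k}\, e(h_{t,k})
\]
for a bound $e_0 = O^*(1/K)$ common to all gates. By induction, $e(g) \le e_0\, \sens(g) = O^*(1/K)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simulation}]
We output $\bm{0}$ and all points $\vx/K$ with $\vx \in \bigcup_\theta \cX_\theta$. Fix one decodable coin $\sigma'$, with shift $\theta$, and let $\mathcal{Y} = \{\bm{0}\} \cup \{\vx/K : \vx \in \cX_\theta\}$. Then $|\mathcal{Y}| \le N = 2T+3$. Let $\vY$ be a point of $\mathcal{Y}$ nearest to $\hY$ in $\|\cdot\|_1$, and let $\nu$ be its law.

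Conditioning on this $\sigma'$ does not change the law of $\hY$, and it forces $\hY' \in \mathcal{Y}$. So Lemma~\ref{lem:decode} gives $\E\|\vY - \hY\|_1 = O(M/K)$.

In~\eqref{eq:drift}, we first replace $v'_{g'_1}$ with $V_b(\hY')$, then with $V_b(\vY)$, and finally replace $w_1$ with $Y_b$. By~\eqref{eq:lip} and Lemmas~\ref{lem:decode} and~\ref{lem:gates}, the total cost is $O^*(1/K)$. By (F), the conditioning in~\eqref{eq:drift} does not change the law of $\vY$. We conclude that
\[
\E_{\vY \sim \nu}[V_b(\vY)(y^\star - Y_b)] \le O^*(1/K) \le \kappa
\]
for all $b$ and $y^\star$, when $K$ is a large enough power of $S$.
\end{proof}

\paragraph{Putting everything together} We now prove Theorems~\ref{thm:main} and~\ref{thm:low}. A Nash equilibrium is a solution to each problem in these theorems, so all of them lie in \PPAD~\cite{Pap94}.

For hardness, take an instance $F$ of Theorem~\ref{thm:brouwer} of size $s$, and let $T = s$. Apply Theorem~\ref{thm:network} with $N = 2T+3$, and then Theorem~\ref{thm:simulation}. For an absolute constant $C_0$, the resulting game has between $s$ and $s^{C_0}$ actions, and its precision is at least $s^{-C_0}$. From an $s^{-C_0}$-CE of rank at most $s$, we obtain a list of points $\vY$. One of the vectors $\vz = \vz_\ell(\vY)$ has $\|F(\vz) - \vz\| \le \gamma/2$. Evaluating $F$ approximately on all of them, we find a solution. This proves Theorem~\ref{thm:main} with $c = 1/C_0$ and $C = C_0$.

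For Theorem~\ref{thm:low}, let $n$ be the least integer for which the prescribed precision satisfies $\epsilon \le s^{-C_0}$. For large $s$, we have $n \ge s^{C_0}$ and $\epsilon \ge s^{-2C_0}$. Duplicate actions until the game is $n \times n$. Merging the duplicates turns a swap $\epsilon$-CE of the new game into a swap $\epsilon$-CE of the old one, and does not increase the rank. With $c = 1/(2C_0)$, we have $\epsilon^{-c} \le s$, as required. Finally, $n$ is polynomial in $s$ in the first part of the theorem, and quasipolynomial in $s$ in the second. \qed

\section{Conclusions and future research}

We have shown that correlated equilibria of two-player games remain \PPAD-hard when the correlation is allowed polynomial rank. Efficient learners therefore need polynomially many rounds in the worst case, unless all of \PPAD{} is tractable. The main open question is the exponent. Sparsity $n$ is easy, and the SoS bound of~\cite{AKS24} suggests that $n^{1-a}$ is hard for every constant $a > 0$. Our construction cannot show this as it stands, since one action holds several labels and each label has more than $T$ possible values. It would also be interesting to obtain polynomial sparsity for coarse correlated equilibria, for which even constant sparsity is open with two players~\cite{CDF+26}.

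\begin{thebibliography}{DIIM04}
\small

\bibitem[ADF+26]{ADF+26} I. Anagnostides, C. Daskalakis, G. Farina, N. Golowich, T. Sandholm, and B. H. Zhang. Fixed sets and the hardness of computing correlated equilibria. arXiv:2610.28141, 2026.

\bibitem[AKS24]{AKS24} I. Anagnostides, A. Kalavasis, and T. Sandholm. Computational lower bounds for regret minimization in normal-form games. arXiv preprint, November 2024.

\bibitem[Aum74]{Aum74} R. Aumann. Subjectivity and correlation in randomized strategies. \emph{Journal of Mathematical Economics}, 1974.

\bibitem[BPR16]{BPR16} Y. Babichenko, C. Papadimitriou, and A. Rubinstein. Can almost everybody be almost happy? In \emph{ITCS}, 2016.

\bibitem[CDF+26]{CDF+26} F. Chen, C. Daskalakis, G. Farina, N. Golowich, and C. Platanos. On the computation of sparse equilibria in normal-form games. arXiv:2612.12219, 2026.

\bibitem[CDT09]{CDT09} X. Chen, X. Deng, and S.-H. Teng. Settling the complexity of computing two-player Nash equilibria. \emph{Journal of the ACM}, 2009.

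\bibitem[DGP09]{DGP09} C. Daskalakis, P. Goldberg, and C. Papadimitriou. The complexity of computing a Nash equilibrium. \emph{SIAM Journal on Computing}, 2009.

\bibitem[DIIM04]{DIIM04} M. Datar, N. Immorlica, P. Indyk, and V. Mirrokni. Locality-sensitive hashing scheme based on $p$-stable distributions. In \emph{SoCG}, 2004.

\bibitem[FGK23]{FGK23} D. Foster, N. Golowich, and S. Kakade. Hardness of independent learning and sparse equilibrium computation in Markov games. In \emph{ICML}, 2023.

\bibitem[FV97]{FV97} D. Foster and R. Vohra. Calibrated learning and correlated equilibrium. \emph{Games and Economic Behavior}, 1997.

\bibitem[Gil98]{Gil98} D. Gillman. A Chernoff bound for random walks on expander graphs. \emph{SIAM Journal on Computing}, 1998.

\bibitem[HM00]{HM00} S. Hart and A. Mas-Colell. A simple adaptive procedure leading to correlated equilibrium. \emph{Econometrica}, 2000.

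\bibitem[KRR14]{KRR14} Y. T. Kalai, R. Raz, and R. Rothblum. How to delegate computations: the power of no-signaling proofs. In \emph{STOC}, 2014.

\bibitem[MT10]{MT10} A. McLennan and R. Tourky. Simple complexity from imitation games. \emph{Games and Economic Behavior}, 2010.

\bibitem[Ope26]{Ope26} OpenAI. The PCP-for-PPAD conjecture: a quasilinear reduction. Preprint, September 2026.

\bibitem[Pap94]{Pap94} C. Papadimitriou. On the complexity of the parity argument and other inefficient proofs of existence. \emph{Journal of Computer and System Sciences}, 1994.

\bibitem[Rou18]{Rou18} T. Roughgarden. Complexity theory, game theory, and economics: the Barbados lectures. arXiv:1801.00734, 2018.

\bibitem[Rub16]{Rub16} A. Rubinstein. Settling the complexity of computing approximate two-player Nash equilibria. In \emph{FOCS}, 2016. arXiv:1606.04550.

\bibitem[SL05]{SL05} G. Stoltz and G. Lugosi. Internal regret in on-line portfolio selection. \emph{Machine Learning}, 2005.

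\bibitem[ZAT+25]{ZAT+25} B. H. Zhang, I. Anagnostides, E. Tewolde, R. E. Berker, G. Farina, V. Conitzer, and T. Sandholm. Expected variational inequalities. arXiv:2502.18605, 2025.

\end{thebibliography}

\end{document}
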